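# Geometric Control of the Fractional Schrödinger Equation via Singularity Reconstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger equation for the integral fractional Laplacian $(-\Delta)^s$ in a bounded $C^2$ domain, with zero exterior condition. Its solutions contain the singular term $d^s$, where $d$ is the distance to the boundary. We split commutators into a regular part and a part carrying the singularity strength $u/d^s$, reconstruct the strength from interior quantities, and eliminate it. This shows that, for all $s\in(0,1)$, high frequency mass travels along generalized billiard rays, including grazing and gliding ones. Consequently the geometric control condition implies exact controllability, in any time if $s>1/2$ and in any time beyond the geometric one if $s=1/2$. Earlier results in several dimensions required a control region of multiplier type. We also prove observability from the singularity strength, up to finitely many eigenfunctions, and quantum ergodicity for ergodic billiards.

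## 1. Introduction

This paper concerns a control problem in a bounded domain $\Omega\subset\mathbb R^n$, $n\ge2$: given $u_0,u_1\in L^2(\Omega)$, find $f\in L^2((0,T)\times\omega)$ such that
$$
\begin{aligned}
i\partial_tu-(-\Delta)^su&=f1_\omega&&\text{in }(0,T)\times\Omega,\\
u&=0&&\text{in }(0,T)\times(\mathbb R^n\setminus\Omega),\\
u(0)=u_0,\quad u(T)&=u_1.
\end{aligned}\tag{1.1}
$$
The operator $(-\Delta)^s$, $0<s<1$, has symbol $|\xi|^{2s}$, and $\omega$ is relatively open in $\overline\Omega$. The equation arises in quantum mechanics based on Lévy paths. For $s=1/2$ it is the half-wave equation for a confined massless particle.

For $s=1$, Lebeau [15] proved that (1.1) is solvable in any time if every generalized billiard ray of some fixed length meets $\omega$. This is the geometric control condition, introduced for the wave equation by Bardos, Lebeau and Rauch [2]. The theory rests on propagation up to the boundary, of singularities [17] or of microlocal measures [10, 8]. It has been extended to $C^2$ boundaries by Burq, Dehman and Le Rousseau [7]. Fractional powers of the Laplacian on closed manifolds were treated by Macià [16].

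The operator in (1.1) is not a function of the Dirichlet Laplacian, so these results do not cover it. The closest work is that of Biccari [3]. He used the fractional Pohozaev identity [19] to prove controllability in $C^{1,1}$ domains for $s\ge1/2$, with $T$ large if $s=1/2$. There $\omega$ must be a neighborhood of the part of the boundary selected by a radial multiplier. The recent boundary results of Biccari, Warma and Zuazua [4] for fractional heat and wave equations use the same geometry. Ivrii [13] studied propagation along transversally reflected trajectories, which suffices for spectral asymptotics. Control requires an analysis of every ray. To our knowledge, tangential rays have not been treated, and the sufficiency of the geometric control condition for (1.1) has remained open.

We settle this question with an argument that has an analogue in numerical analysis. For a Riemann–Liouville boundary value problem, Jin and Zhou [14], inspired by work of Cai and Kim, split off the explicit boundary singularity. They express its strength by an interior integral and eliminate it, which leaves a closed problem for the regular part. In our setting the splitting near $\partial\Omega$ is
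$$
u=u^r+(\gamma u)\,d^s,\qquad \gamma u=(u/d^s)|_{\partial\Omega},\qquad u^r=o(d^s).
$$
The generalized Pohozaev identity of Djitte, Fall and Weth [9] serves as the reconstruction formula. We apply it repeatedly inside a spectral subspace, and then eliminate $\gamma u$ using only the sign of its contribution. The result is a closed kinetic problem whose solutions are superpositions of rays (Theorem 4.1). No boundary parametrix is needed.

The main consequence is Theorem 5.1. If $\Omega$ is $C^2$ and every ray of length $L$ meets $\omega$, then free solutions satisfy
$$
\|u_0\|_{L^2(\Omega)}^2\le C\int_0^T\!\!\int_\omega|u|^2\,dx\,dt,
$$
and (1.1) is solvable. This holds for all $T>0$ if $s>1/2$, and for all $T>L$ if $s=1/2$. In a disc, for example, $\omega$ may be an arbitrarily thin strip around a diameter.

Section 2 recalls the known facts that we use and describes the rays. Section 3 carries out the reconstruction, and Section 4 proves the propagation theorem. Controllability and its sharpness are the subject of Section 5, and Section 6 extends the approach to ergodic billiards. Constants $C$ may change from line to line and never depend on the small parameter $h$.

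## 2. Preliminaries

Unless stated otherwise, $0<s<1$ and $\Omega$ is of class $C^{1,1}$. We require class $C^2$ in Sections 2.3, 4 and 5. Let $d$ be the signed distance to $\partial\Omega$, positive inside, and let $N=\nabla d$ near $\partial\Omega$, so that $N$ is the inward normal. Functions on $\Omega$ are extended by zero, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\mathbb R^n)$. We put $\mathcal S=\overline\Omega\times\mathbb S^{n-1}$.

### 2.1. The fractional Dirichlet problem

Write $P=(-\Delta)^s$ for the operator on $\mathbb R^n$, and $\widetilde H^\tau(\Omega)$ for the closure of $C_c^\infty(\Omega)$ in $H^\tau=H^\tau(\mathbb R^n)$. The form
$$
\mathcal E(u,w)=\langle Pu,w\rangle=\frac{c_{n,s}}2\iint\frac{(u(x)-u(y))\overline{(w(x)-w(y))}}{|x-y|^{n+2s}}\,dx\,dy
$$
on $\widetilde H^s(\Omega)$ defines a positive self-adjoint operator $A$ in $L^2(\Omega)$. Let $\phi_j$ be a real orthonormal basis of eigenfunctions, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$, and let $\mathcal F$ be its linear span.

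For a real vector field $Z\in C_c^1(\mathbb R^n)$, define $\mathcal E_Z$ by inserting in the double integral the factor
$$
\operatorname{div}Z(x)+\operatorname{div}Z(y)-(n+2s)\frac{(Z(x)-Z(y))\cdot(x-y)}{|x-y|^2}.
$$

The next theorem lists known results. Part (a) is from [18, 19]. Part (b) is the polarized form of the identity in [9], which extends [19]. Part (c) follows from the Besov estimates of [5] by interpolation, and part (d) is [11, Theorem 1.2].

**Theorem 2.1.**

(a) *Every $u\in\mathcal F$ lies in $C^s(\mathbb R^n)\cap C^1(\Omega)$ and satisfies $|\nabla u|\le C_ud^{s-1}$ in $\Omega$. The quotient $u/d^s$ is Hölder continuous on $\overline\Omega$. Its boundary value is denoted by $\gamma u$.*

(b) *For $u,w\in\mathcal F+C_c^\infty(\Omega)$,*
$$
(Au,Z\cdot\nabla w)+(Z\cdot\nabla u,Aw)=\Gamma(1+s)^2\int_{\partial\Omega}Z\cdot N\,\gamma u\,\overline{\gamma w}\,dS-\mathcal E_Z(u,w).\tag{2.1}
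$$

(c) *For $0\le\vartheta<1/2$, $\|A^{-1}f\|_{H^{s+\vartheta}}\le C\|f\|_{H^{\vartheta-s}(\Omega)}$.*

(d) *If $u\in H^s$ and both $u$ and $Pu$ vanish in a nonempty open set, then $u=0$.*

By (a), $\mathcal F\subset W^{1,1}(\mathbb R^n)\cap C_c(\mathbb R^n)$, so the integrals in (2.1) converge absolutely.

### 2.2. Spectral windows

For $0<h\le1$ let
$$
E_h=\operatorname{span}\{\phi_j:\ \tfrac12\le h^{2s}\lambda_j\le2\},
$$
and let $\Pi$ be the orthogonal projection of $L^2(\mathbb R^n)$ onto $E_h$.

**Lemma 2.1.** *If $-1/2<\tau<s+1/2$, then $\|w\|_{H^\tau}\le Ch^{-\tau}\|w\|$ for all $w\in E_h$.*

*Proof.* For $0\le\tau\le s$, interpolate the bound $\mathcal E(w,w)\le2h^{-2s}\|w\|^2$.

For $\tau>s$, Theorem 2.1(c) gives $\|w\|_{H^\tau}\le C\|Aw\|_{H^{\tau-2s}(\Omega)}$. If $\tau\le2s$, interpolate between $\|Aw\|_{H^{-s}(\Omega)}\le Ch^{-s}\|w\|$ and $\|Aw\|\le2h^{-2s}\|w\|$. If $\tau>2s$, the claim follows from the one for $\tau-2s$, because $Aw\in E_h$.

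Now let $\tau=-\rho<0$ and $\varphi\in H^\rho$. Since $\rho<1/2$, multiplication by $1_\Omega$ is bounded from $H^\rho$ to $\widetilde H^\rho(\Omega)$. The norm of $\Pi:\widetilde H^s(\Omega)\to L^2$ is at most $Ch^s$. For $\rho\le s$, interpolation therefore gives
$$
|(w,\varphi)|=|(w,\Pi1_\Omega\varphi)|\le Ch^\rho\|w\|\,\|\varphi\|_{H^\rho}.
$$
For $\rho>s$ we have
$$
|(w,\varphi)|=|\mathcal E(A^{-1}w,1_\Omega\varphi)|\le C\|A^{-1}w\|_{H^{\tau+2s}}\|\varphi\|_{H^\rho},
$$
which reduces the claim to the one for $\tau+2s$. Both reductions end after finitely many steps. ∎

By an *operator of order $m$* we mean the sum of two operators: a classical pseudodifferential operator of order $m$, with estimates uniform in $x$, and an operator bounded between any two spaces $H^\tau$. Thus $P$ has order $2s$. By duality, Lemma 2.1 shows that for $Q$ of order $2\tau$, with $-1/2<\tau<s+1/2$,
$$
\|h^{2\tau}\Pi Qr\|\le Ch^\tau\|r\|_{H^\tau}.\tag{2.2}
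$$

### 2.3. Rays and the geometric control condition

Let $\Omega$ be $C^2$. We describe rays as motions with elastic impacts, in the manner of Schatzman [20]. A *ray* is a Lipschitz curve $X:\mathbb R\to\overline\Omega$ such that
$$
|\dot X|=1\ \text{ a.e.},\qquad \ddot X=N(X)M\ \text{ in distributions}.\tag{2.3}
$$
Here the *reaction* $M$ is a nonnegative Radon measure carried by $\{t:X(t)\in\partial\Omega\}$. Rays are straight inside $\Omega$. The next lemma shows that they are generalized rays in the sense of Melrose and Sjöstrand; see [12, Definition 24.3.7].

**Lemma 2.2.** *Let $X$ be a ray with $X(t_0)\in\partial\Omega$, and put $k=\dot X\cdot\nabla^2d(X)\dot X$ near $t_0$.*

(a) *If $N\cdot\dot X(t_0-)\ne0$, then $t_0$ is an isolated contact time and the reflection is specular.*

(b) *Otherwise $\dot X$ is differentiable at $t_0$, with derivative $\max(-k(t_0),0)N$. If $k(t_0)>0$, the ray is straight near $t_0$.*

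*Proof.* Put $z=d(X)\ge0$ and $Y=\dot X-\dot zN(X)$. By (2.3),
$$
\ddot z=k+M,\qquad \dot Y=-kN-\dot z\,\nabla^2d\,\dot X.
$$
Hence $Y$ is Lipschitz. Since $(\nabla^2d)N=0$, the function $k=Y\cdot\nabla^2d\,Y$ is continuous. Moreover $\dot z^2=1-|Y|^2$ is Lipschitz, with derivative $2k\dot z$. Part (a) follows, because $\dot z(t_0-)\le0\le\dot z(t_0+)$.

In case (b) we obtain $|\dot z(t)|\le\big|\int_{t_0}^t|k|\big|$. There are three possibilities.

- If $k(t_0)>0$, comparison with $\ddot z=k+M$ gives $M=0$ near $t_0$.
- If $k(t_0)=0$, then $\dot z=o(|t-t_0|)$.
- If $k(t_0)<0$, then again $\dot z=o(|t-t_0|)$, since
$$
\dot z(t)^2=2k(t_0)z(t)+2\int_{t_0}^t(k-k(t_0))\dot z\le o(|t-t_0|^2).
$$

In the last two cases, the derivative of $\dot X$ at $t_0$ is $\dot Y(t_0)=-k(t_0)N$. ∎

Let $\omega\subset\overline\Omega$ and $\Sigma\subset\partial\Omega$ be relatively open. One of them may be empty.

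**Assumption 2.2 (geometric control in length $L$).** *Every ray either meets $\omega$ at some time in $(0,L)$, or satisfies $M(\{t\in(0,L):X(t)\in\Sigma\})>0$.*

**Remark 2.1.** The usual interior and boundary conditions of [2] imply Assumption 2.2. For $\omega$ this follows from Lemma 2.2. For $\Sigma$, a ray that touches $\Sigma$ with no reaction nearby is locally a straight segment in $\overline\Omega$. This cannot happen at a nondiffractive point in the sense of [2].

## 3. Singularity reconstruction and a closed interior problem

### 3.1. Splitting of the commutators

We measure time in units in which waves of frequency $1/h$ have speed one, and set
$$
G=\frac{h^{2s-1}}{2s}A,\qquad \kappa=\frac{\Gamma(1+s)^2}{2s},\qquad H=\partial_t+\xi\cdot\nabla_x.
$$
An *elementary symbol* is either a real function $g=c(x)$ with $c\in C_c^\infty(\mathbb R^n)$, or a real function $g=Z(x)\cdot\xi$ with $Z\in C_c^1(\mathbb R^n)$. It is *tangential* if it is of the first type, or if $Z\cdot N=0$ on $\partial\Omega$. To the two types we associate the following operators on $E_h$:
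$$
\widehat gw=\Pi(cw),\qquad\text{respectively}\qquad \widehat gw=-ih\Pi(Z\cdot\nabla w).
$$

**Lemma 3.1.** *For every elementary symbol,*
$$
i[G,\widehat g]=R_g+S_g\quad\text{on }E_h.\tag{3.1}
$$
*If $g=c$, then $S_g=0$ and $R_g=\frac i{2s}h^{2s-1}\Pi[P,c]$. If $g=Z\cdot\xi$, then*
$$
\begin{aligned}
(R_gu,w)&=\frac{h^{2s}}{2s}\big[((\operatorname{div}Z)Au,w)-\mathcal E_Z(u,w)\big],\\
(S_gu,w)&=\kappa h^{2s}\int_{\partial\Omega}Z\cdot N\,\gamma u\,\overline{\gamma w}\,dS.
\end{aligned}
$$
*The operators $\widehat g$ and $R_g$ are bounded uniformly in $h$. In the second case their norms are at most $C\|Z\|_{C^1}$.*

*Proof.* For $g=c$ we have $([A,\widehat g]u,w)=\mathcal E(cu,w)-\mathcal E(u,cw)$, which gives (3.1). The commutator $[P,c]$ has order $2s-1$, so (2.2) and Lemma 2.1 bound $R_g$.

For $g=Z\cdot\xi$,
$$
(i[G,\widehat g]u,w)=\frac{h^{2s}}{2s}\big[(Z\cdot\nabla u,Aw)-(Z\cdot\nabla Au,w)\big].
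$$
Integrate the last term by parts and use (2.1) to obtain (3.1). The bounds follow from Lemma 2.1 and the estimates
$$
|(Z\cdot\nabla u,w)|\le C\|Z\|_{C^1}\|u\|_{H^{1/2}}\|w\|_{H^{1/2}},\qquad
|\mathcal E_Z(u,w)|\le C\|Z\|_{C^1}\|u\|_{H^s}\|w\|_{H^s}.\qquad∎
$$

Let $u(t)=e^{-itG}v$ with $v\in E_h$, and let $g=Z\cdot\xi$. Integrating (3.1) in time reconstructs the strength from bounded interior quantities:
$$
\kappa h^{2s}\int_{t_1}^{t_2}\!\!\int_{\partial\Omega}Z\cdot N|\gamma u|^2\,dS\,dt=(\widehat gu,u)\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}(R_gu,u)\,dt.\tag{3.2}
$$
Since $\widehat g$ maps $E_h$ into itself, (3.1) can be iterated without loss of regularity. We next identify the limits of the resulting products.

### 3.2. The limit of the regular part

Fix a sequence $h\to0$ and functions satisfying
$$
v_h\in E_h,\qquad\|v_h\|=1,\qquad\|(h^{2s}A-1)v_h\|\to0,\qquad u_h(t)=e^{-itG}v_h.\tag{3.3}
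$$
Write $\operatorname{Op}(a)=a(t,x,hD_x)$. By the standard construction [22, Chapter 5], there is a nonnegative Radon measure $\mu$ such that, along a subsequence,
$$
\int(\operatorname{Op}(a)u_h,u_h)\,dt\to\int a\,d\mu\qquad\text{for all }a\in C_c^\infty(\mathbb R^{1+2n}).\tag{3.4}
$$
It is carried by $\{x\in\overline\Omega\}$.

Put $\sigma=(1+s)/2$, which exceeds both $s$ and $1/2$. By Lemma 2.1, $\langle hD\rangle^\sigma u_h(t)$ is bounded in $L^2$, so no mass escapes to infinity. Hence the $t$-marginal of $\mu$ is $dt$, and $\langle\xi\rangle^{2\sigma}$ is $\mu$-integrable over bounded time intervals. Also, (3.4) extends to smooth symbols with bounded derivatives and compact support in $t$.

For $w_h\in L^2(\mathbb R^{1+n})$ and $b\in L^2(\mu)$, write $w_h\sim b$ if
$$
\lim_{j\to\infty}\limsup_{h\to0}\|w_h-\operatorname{Op}(a_j)u_h\|_{L^2(\mathbb R^{1+n})}=0
$$
for some, hence every, sequence $a_j\in C_c^\infty$ converging to $b$ in $L^2(\mu)$. This relation is linear and passes to limits of approximations that are uniform in $h$. The symbolic calculus gives two rules.

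- If $w_h\sim b$ and $w_h'\sim b'$, then $\int(w_h,w_h')\,dt\to\int b\overline{b'}\,d\mu$.
- If $a$ is smooth with bounded derivatives and $w_h\sim b$, then $\operatorname{Op}(a)w_h\sim ab$. If $a$ also has compact support in $t$, then $\operatorname{Op}(a)u_h\sim a$.

Fix $\chi\in C_c^\infty(\{1/2<|\xi|<2\})$ with $0\le\chi\le1$ and $\chi=1$ near $\mathbb S^{n-1}$.

**Lemma 3.2.** *The measure $\mu$ is carried by $\mathbb R\times\mathcal S$. If $w_h\sim b$, then $\Pi w_h\sim b$.*

*Proof.* Both claims use inward translations. Let $c\in C_c^\infty(\mathbb R^{1+n})$ be real and let $y\in\mathbb R^n$. Call $(c,y)$ admissible if $y\cdot N(x)>0$ on $\operatorname{supp}c\cap(\mathbb R\times\partial\Omega)$. Then, for small $h$, the function
$$
p_h(t,x)=c(t,x)u_h(t,x-hy)
$$
is supported in $\mathbb R\times\Omega$, so $p_h(t)\in\widetilde H^s(\Omega)$. Moreover $p_h\sim ce^{-iy\cdot\xi}$, and $\langle hD\rangle^\sigma p_h$ is bounded.

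By (3.3),
$$
\int\langle(h^{2s}P-1)u_h,p_h\rangle\,dt=\int((h^{2s}A-1)u_h,p_h)\,dt\to0.
$$
For each $\varepsilon>0$, the symbol $|\xi|^{2s}-1$ can be approximated by a function in $C_c^\infty$ with error at most $\varepsilon\langle\xi\rangle^{2\sigma}$. Hence
$$
\int c\,e^{iy\cdot\xi}(|\xi|^{2s}-1)\,d\mu=0.
$$
Disintegrate $\mu$ into measures $\mu_{t,x}(d\xi)$. For almost every $(t,x)$, the continuous function
$$
F(y)=\int e^{iy\cdot\xi}(|\xi|^{2s}-1)\,d\mu_{t,x}
$$
vanishes at all rational $y$ in an open half-space. Since $F(-y)=\overline{F(y)}$, it vanishes identically. Thus $(|\xi|^{2s}-1)\mu=0$, which is the first claim.

It follows that $(h^{2s}P-1)\chi(hD)p_h$ and $(1-\chi(hD))p_h$ tend to zero in $L^2(\mathbb R^{1+n})$. By interpolation, so does $\langle hD\rangle^s(1-\chi(hD))p_h$. Therefore
$$
(1+h^{2s}P)^{-1/2}(h^{2s}P-1)p_h\to0\quad\text{in }L^2(\mathbb R^{1+n}).
$$
Since $p_h(t)\in\widetilde H^s(\Omega)$, testing against $\widetilde H^s(\Omega)$ gives the same statement with $A$ in place of $P$. The function $|\lambda-1|/\sqrt{1+\lambda}$ is bounded below on $[0,\infty)\setminus[1/2,2]$. Hence $(1-\Pi)p_h\to0$.

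It remains to see that the symbols $ce^{-iy\cdot\xi}$ with $(c,y)$ admissible span a dense subspace of $L^2(\mu)$. Near any point $(t,x)$, the admissible vectors $y$ contain a fixed open set. The corresponding exponentials span a dense subspace of $C(\mathbb S^{n-1})$, because the Fourier transform of a measure on the sphere is real analytic. A partition of unity gives the required density. ∎

**Lemma 3.3.** *Let $w_h\in L^2(\mathbb R;E_h)$ and $w_h\sim b$. For every elementary symbol $g$,*
$$
\widehat gw_h\sim gb,\qquad R_gw_h\sim(Hg)b.
$$

*Proof.* Let $Q$ have order $2\tau$, with $-1/2<\tau<s+1/2$, and principal symbol $q$. We first show that
$$
h^{2\tau}\Pi Qw_h\sim qb.\tag{3.5}
$$
The remainder $r_h=(1-\chi(hD))w_h$ tends to zero in $L^2$. Interpolation with Lemma 2.1 gives $h^\tau r_h\to0$ in $L^2(\mathbb R;H^\tau)$. By (2.2), $r_h$ does not contribute to (3.5). On the other hand, $h^{2\tau}Q\chi(hD)=\operatorname{Op}(q\chi)+O(h)$ as operators on $L^2$. So (3.5) follows from Lemma 3.2.

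Taking $Q=c$ and $Q=\frac i{2s}[P,c]$ settles the case $g=c$.

Let $g=Z\cdot\xi$. By the bounds in Lemma 3.1 we may assume that $Z$ is smooth. The choice $Q=-iZ\cdot\nabla$ handles $\widehat g$. By (2.1) on $C_c^\infty(\Omega)$ and density, $\mathcal E_Z$ is the form on $\widetilde H^s(\Omega)$ of
$$
Q_Z=(\operatorname{div}Z)P-[P,Z\cdot\nabla].
$$
On $|\xi|=1$, the principal symbol of $Q_Z$ is $\operatorname{div}Z-2sHg$. Also $h^{2s}Aw_h=h^{2s}\Pi Pw_h\sim b$. The two divergence terms in $R_g$ cancel in the limit, and $R_gw_h\sim(Hg)b$. ∎

### 3.3. Elimination of the singularity strength

Let $\mathcal B$ be the real algebra spanned by the products $\theta(t)g_1\cdots g_m$, where $m\ge0$, $\theta\in C_c^\infty(\mathbb R)$ is real, and all $g_j$ are tangential. Parts (a) and (b) below involve $\mu$ alone. Part (c) recovers the strength from $\mu$.

**Theorem 3.1.** *Let $b\in\mathcal B$, and let $g=Z\cdot\xi$ be elementary.*

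(a) $\int Hb\,d\mu=0$.

(b) *If $Z\cdot N\ge0$ on $\partial\Omega$, then $\int H(gb^2)\,d\mu\le0$.*

(c) *For real $\theta\in C_c^\infty(\mathbb R)$,*
$$
\kappa h^{2s}\int\!\!\int_{\partial\Omega}\theta^2Z\cdot N|\gamma u_h|^2\,dS\,dt\to-\int H(\theta^2g)\,d\mu.
$$

*Proof.* The operator $\mathcal L=\partial_t+iG$ is skew-symmetric on $C_c^\infty(\mathbb R;E_h)$, and $\mathcal Lu_h=0$. We claim that there are $w_h\in C_c^\infty(\mathbb R;E_h)$, supported in a fixed bounded interval, such that
$$
w_h\sim b,\qquad\mathcal Lw_h\sim Hb.\tag{3.6}
$$
For $b=\theta$ take $w_h=\theta u_h$. Suppose that (3.6) holds and that $g_1$ is tangential. Then $S_{g_1}=0$, and Lemma 3.3 gives $\widehat g_1w_h\sim g_1b$ and
$$
\mathcal L\widehat g_1w_h=\widehat g_1\mathcal Lw_h+R_{g_1}w_h\sim H(g_1b).
$$
The claim follows by induction and linearity.

Part (a) is the limit of the identity $\int(\mathcal Lw_h,u_h)\,dt=0$. Next, (3.1) and skew-symmetry give
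$$
\int(S_gw_h,w_h)\,dt=-\int\big[(\widehat gw_h,\mathcal Lw_h)+(\widehat g\mathcal Lw_h,w_h)+(R_gw_h,w_h)\big]\,dt.
$$
By Lemma 3.3, the right side tends to $-\int H(gb^2)\,d\mu$. The left side is nonnegative if $Z\cdot N\ge0$, which proves (b). The choice $w_h=\theta u_h$ gives (c). ∎

## 4. Propagation along rays

Now let $\Omega$ be $C^2$. Extend $N$ from a neighborhood of $\partial\Omega$ to a field in $C_c^1(\mathbb R^n)$, and put
$$
\zeta=N\cdot\xi,\qquad\xi'=\xi-\zeta N.
$$
Only values of symbols for $x$ near $\overline\Omega$ matter, so we omit cutoffs at infinity.

### 4.1. A kinetic equation

The next lemma is a counterpart of the transport equation of Gérard and Leichtnam [10]. We borrow their decomposition of a symbol into parts that are even and odd in $\zeta$.

**Lemma 4.1.** *There is a nonnegative Radon measure $\varpi$ on $\mathcal K=\mathbb R\times\partial\Omega\times\{|\xi|\le1\}$ such that*
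$$
\partial_t\mu+\operatorname{div}_x(\xi\mu)+\operatorname{div}_\xi(N\varpi)=0\quad\text{in }\mathcal D'(\mathbb R^{1+2n}).\tag{4.1}
$$

*Proof.* Put $\ell(b)=-\int H(\zeta b)\,d\mu$. We first show that $\ell(b)\ge0$ whenever $b\in\mathcal B$ is nonnegative on $\mathbb R\times\partial\Omega\times\mathbb S^{n-1}$.

Take $\theta=1$ on the time support of $b$, and let $\varepsilon>0$. There is $c\in C_c^\infty(\Omega)$ such that $F=b+\varepsilon+c^2\ge\varepsilon/2$ on $\mathbb R\times\mathcal S$. Choose polynomials $p_j$ converging to the square root in $C^1$ on an interval containing the values of $F$ there. Then $\theta p_j(F)\in\mathcal B$, and Theorem 3.1(b) gives $\ell(\theta^2F)\ge0$ in the limit. Since $c^2\zeta$ is tangential, $\ell(\theta^2c^2)=0$ by Theorem 3.1(a). Hence $\ell(b)\ge-\varepsilon\ell(\theta^2)$, and we let $\varepsilon\to0$.

Let $\mathcal A$ be the real span of the symbols $\theta(t)c(x)\xi^\beta$, with $\theta$ and $c$ smooth and compactly supported. The components of $\xi'$ are tangential, and on $|\xi|=1$,
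$$
\xi=\xi'+\zeta N,\qquad \zeta^2=1-|\xi'|^2-(1-|N|^2)\zeta^2.
$$
The last term is a product of two tangential symbols, because $1-|N|^2$ vanishes near $\partial\Omega$. Thus each $a\in\mathcal A$ has the form
$$
a=b_0+b_1\zeta\quad\text{on }|\xi|=1,
$$
where $b_0$ and $b_1$ are sums of elements of $\mathcal B$ multiplied by products of the $C^1$ functions $N_j$.

Such factors are harmless. Approximate them in $C^1$ by smooth functions. Then $\int Hb_0\,d\mu=0$ follows in the limit. The positivity of $\ell$ also extends to $b_1$, after adding to the approximants a multiple of $\theta^2$ that tends to zero.

Over $\partial\Omega$, the symbols $b_0$ and $b_1$ depend on $\xi$ only through $\xi'$. There, for $|\xi|=1$ and $\zeta\ne0$,
$$
b_1=\frac{a(t,x,\xi'+\zeta N)-a(t,x,\xi'-\zeta N)}{2\zeta}.
$$
If $N\cdot\nabla_\xi a\ge0$ on $\mathcal K$, this quotient is nonnegative, and by continuity $b_1\ge0$ on $\mathbb R\times\partial\Omega\times\mathbb S^{n-1}$. Hence $-\int Ha\,d\mu=\ell(b_1)\ge0$.

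Consequently
$$
(N\cdot\nabla_\xi a)|_{\mathcal K}\longmapsto-\int Ha\,d\mu
$$
is a well defined positive functional on a subspace of $C_c(\mathcal K)$. Every function in $C_c(\mathcal K)$ is dominated by an element of this subspace: take $a=\theta Z\cdot\xi$, with $Z$ smooth and $Z\cdot N>0$ on $\partial\Omega$. By M. Riesz's extension theorem, the functional is given by a nonnegative Radon measure $\varpi$. This is (4.1) tested on $\mathcal A$. Polynomial approximation in $C^1$ on compact sets extends it to all test functions. ∎

### 4.2. Superposition of rays

**Theorem 4.1.** *Let $\Omega$ be $C^2$, let $0<s<1$, and let $u_h$ and $\mu$ satisfy (3.3) and (3.4). There is a random ray $X$, with reaction $M$, such that*
$$
\int a\,d\mu=\mathbb E\int a(t,X(t),\dot X(t))\,dt\tag{4.2}
$$
*for all $a\in C_c(\mathbb R^{1+2n})$, and*
$$
\kappa h^{2s}\int\!\!\int_{\partial\Omega}c\,|\gamma u_h|^2\,dS\,dt\to\mathbb E\int c(t,X(t))\,dM(t)\tag{4.3}
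$$
*for all $c\in C_c(\mathbb R\times\partial\Omega)$.*

*Proof.* We adapt the proof of the superposition principle [1, Section 8.2] to the singular force in (4.1). Let $\eta_\varepsilon$ be a nonnegative mollifier at scale $\varepsilon$, compactly supported in $t$ and Gaussian in $(x,\xi)$. Put
$$
\varrho=\eta_\varepsilon*\mu,\qquad V=\frac{\eta_\varepsilon*(\xi\mu)}\varrho,\qquad F=\frac{\eta_\varepsilon*(N\varpi)}\varrho,\qquad f=\frac{\eta_\varepsilon*\varpi}\varrho.
$$
These functions are smooth, $|V|\le1$ and $|F|\le f$. Each $\varrho(t,\cdot)$ is a positive probability density.

By (4.1), $\varrho$ solves the continuity equation with velocity $(V,F)$, and this velocity is $\varrho$-integrable over bounded time intervals. Under these conditions almost every characteristic is global and the flow transports $\varrho$ [1, Proposition 8.1.8]. We obtain a random curve $(X_\varepsilon,\Xi_\varepsilon)$ with velocity $(V,F)$, whose law at time $t$ is $\varrho(t,\cdot)$. Set $M_\varepsilon=f(t,X_\varepsilon,\Xi_\varepsilon)\,dt$.

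For a bounded open interval $I$, define
$$
\begin{aligned}
J_I(X,\Xi,M)={}&|\dot X-\Xi|(I)+|\dot\Xi-N(X)M|(I)\\
&+\int_I\operatorname{dist}((X,\Xi),\mathcal S)\,dt+\int_I|d(X)|\,dM,
\end{aligned}
$$
where $|\cdot|(I)$ denotes total variation on $I$. Then
$$
\mathbb EJ_I(X_\varepsilon,\Xi_\varepsilon,M_\varepsilon)=\int_I\!\iint\big(|V-\xi|+|F-Nf|+\operatorname{dist}((x,\xi),\mathcal S)+|d|f\big)\varrho\le C_I\varepsilon.
$$
Indeed, the first moment of $\eta_\varepsilon$ is $O(\varepsilon)$, the field $N$ is Lipschitz, and $\mu$ and $\varpi$ are carried by $\mathbb R\times\mathcal S$ and $\mathcal K$. Similarly $\mathbb EM_\varepsilon(I)\le C_I$.

The curves $X_\varepsilon$ are 1-Lipschitz, the variation of $\Xi_\varepsilon$ on $I$ is at most $M_\varepsilon(I)$, and the initial values have bounded first moments. So the laws of the triples are tight for the following topologies: locally uniform convergence of $X$, $L^1_{\rm loc}$ convergence of $\Xi$, and vague convergence of $M$.

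Each $J_I$ is lower semicontinuous. Hence, under a limit law, $J_I=0$ almost surely for all $I$. This means that $X$ is a ray with $\dot X=\Xi$ and reaction $M$. The functional $\int a(t,X,\Xi)\,dt$ is bounded and continuous, which gives (4.2).

Finally, let $a=\theta(t)^2c_0(x)\zeta$ with $c_0$ smooth. Along a ray, $a(t,X,\dot X)$ has compact support, and its derivative is $Ha\,dt+\theta^2c_0(X)\,dM$. Thus
$$
-\int Ha\,d\mu=\mathbb E\int\theta^2c_0(X)\,dM.
$$
Theorem 3.1(c) with $Z=c_0N$ gives (4.3) for $c=\theta^2c_0$. Linearity, positivity and density give the general case. ∎

**Remark 4.1.** Formula (4.3) identifies the squared singularity strength with the pressure of the rays on the boundary. The sign in Theorem 3.1(b) is what prevents mass from creeping along a concave part of $\partial\Omega$.

## 5. Observability and exact controllability

For $v\in\mathcal F$ define the observation
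$$
\mathcal Ov=\big(v|_\omega,\ (\gamma A^{-1/2}v)|_\Sigma\big)\in L^2(\omega)\oplus L^2(\Sigma).
$$

### 5.1. Observability estimates

We begin with a single frequency window.

**Lemma 5.1.** *Let $0<s<1$. For all $v\in E_h$,*
$$
\int_0^1\|\mathcal Oe^{-itG}v\|^2dt\le C\|v\|^2.\tag{5.1}
$$
*Under Assumption 2.2 there is $\delta>0$ such that*
$$
\int_0^L\|\mathcal Oe^{-itG}v\|^2dt\ge\delta\|v\|^2\tag{5.2}
$$
*whenever $h\le\delta$, $v\in E_h$ and $\|(h^{2s}A-1)v\|\le\delta\|v\|$.*

*Proof.* For (5.1), apply (3.2) with $Z=N$ to the datum $h^{-s}A^{-1/2}v$.

If (5.2) fails for every $\delta$, there is a sequence (3.3) with $\mathcal Ou_h\to0$ in $L^2(0,L)$. Apply (5.1) to $(h^sA^{1/2}-1)v_h$, which tends to zero. It follows that $h^s\gamma u_h\to0$ in $L^2((0,L)\times\Sigma)$.

By Theorem 4.1, almost surely the ray $X$ spends no time in $\omega$ and has no reaction on $\Sigma$ during $(0,L)$. Since $\omega$ is relatively open, $X$ does not meet $\omega$ during $(0,L)$. This contradicts Assumption 2.2. ∎

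Let $\mathcal N$ be the span of all eigenfunctions $\phi$ of $A$ with $\mathcal O\phi=0$. Put $T_*=0$ if $s>1/2$, and $T_*=L$ if $s=1/2$. Our main result follows.

**Theorem 5.1.** *Let $\Omega$ be a bounded $C^2$ domain, let $1/2\le s<1$, and let Assumption 2.2 hold. Then $\mathcal N$ is finite dimensional, and for every $T>T_*$,*
$$
C^{-1}\|v\|^2\le\int_0^T\|\mathcal Oe^{-itA}v\|^2dt\le C\|v\|^2\qquad\text{for all }v\in L^2(\Omega),\ v\perp\mathcal N.\tag{5.3}
$$
*Here $v\mapsto\mathcal Oe^{-itA}v$ is extended from $\mathcal F$ by continuity. In particular:*

(a) *If $\Sigma=\emptyset$, then $\mathcal N=\{0\}$. Problem (1.1) is solvable for all $u_0,u_1\in L^2(\Omega)$, with $\|f\|_{L^2}\le C(\|u_0\|+\|u_1\|)$.*

(b) *If $\omega=\emptyset$, then for all $u_0\in\widetilde H^s(\Omega)$ orthogonal to $\mathcal N$,*
$$
C^{-1}\mathcal E(u_0,u_0)\le\int_0^T\!\!\int_\Sigma|\gamma e^{-itA}u_0|^2\,dS\,dt\le C\mathcal E(u_0,u_0).
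$$

*Proof. Step 1: change of time.* We have $A=\nu G$ with $\nu=2sh^{1-2s}\ge1$. Summing (5.1) over consecutive intervals gives
$$
\int_0^1\|\mathcal Oe^{-itA}v\|^2dt\le C\|v\|^2\qquad(v\in E_h).\tag{5.4}
$$
Fix a compact interval $I\subset(0,T)$ with $|I|>T_*$. For small $h$ we have $\nu|I|\ge L$, so $\nu I$ contains at least $\nu|I|/(2L)$ disjoint intervals of length $L$. For $v$ as in (5.2), this gives
$$
\int_I\|\mathcal Oe^{-itA}v\|^2dt\ge\delta_1\|v\|^2,\qquad\delta_1=\frac{\delta|I|}{2L}.\tag{5.5}
$$

*Step 2: averaging over windows.* For $v\in\mathcal F$ and $K>0$, put
$$
v_\lambda=1_{[\lambda,\lambda+K]}(A)v,\qquad e(t)=\|\mathcal Oe^{-itA}v\|^2.
$$
The Fejér kernel $\Phi_K(t)=(1-\cos Kt)/(\pi Kt^2)$ has Fourier transform $(1-|\cdot|/K)_+$. Expanding in eigenfunctions gives
$$
\frac1K\int_{\mathbb R}\|\mathcal Oe^{-itA}v_\lambda\|^2d\lambda=(\Phi_K*e)(t),\qquad\frac1K\int_{\mathbb R}\|v_\lambda\|^2d\lambda=\|v\|^2.\tag{5.6}
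$$

First take $K=1$. For $\lambda\ge1$, estimate (5.4) applies to $v_\lambda$ with $h=\lambda^{-1/(2s)}$. For $\lambda<1$ the same bound holds, since $v_\lambda$ lies in a fixed finite dimensional space. As $\Phi_1$ is bounded below on $[-1,1]$, integrating (5.6) over $(0,1)$ yields $\int_0^1e\le C\|v\|^2$. By unitarity this holds on every unit interval, which proves the upper bound in (5.3).

Next let $K$ be large. Suppose that $v$ involves only eigenvalues above a sufficiently large $\lambda_*=\lambda_*(K)$. Then (5.5) applies to every nonzero $v_\lambda$. The function $1_I*\Phi_K$ is at most 1, and outside $(0,T)$ it is at most $CK^{-1}(1+t^2)^{-1}$. Integrating (5.6) over $I$, we get
$$
\delta_1\|v\|^2\le\int(1_I*\Phi_K)\,e\,dt\le\int_0^Te\,dt+\frac CK\|v\|^2.
$$
Fix $K$ so that the last term can be absorbed. Together with the upper bound, this gives for all $v\in L^2(\Omega)$
$$
\|v\|^2\le C\int_0^T\|\mathcal Oe^{-itA}v\|^2dt+C\|1_{[0,\lambda_*]}(A)v\|^2.\tag{5.7}
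$$

*Step 3: low frequencies.* We use the compactness and uniqueness argument of [2]. Let $\mathcal N_T$ be the space of data whose observation vanishes on $(0,T)$. By (5.7) and the Peetre–Tartar lemma, $\mathcal N_T$ is finite dimensional, and the lower bound in (5.3) holds on $\mathcal N_T^\perp$.

The spaces $\mathcal N_{T'}$, $T'>T_*$, decrease as $T'$ grows. Hence $\mathcal N_{T_1}=\mathcal N_{T_2}$ for some $T_*<T_1<T_2<T$. This space is invariant under $e^{-itA}$ for $0\le t\le T_2-T_1$. Being finite dimensional, it is invariant for all $t$ and is spanned by eigenfunctions. It therefore equals $\mathcal N$, and so does $\mathcal N_T$. This proves (5.3).

In case (a), Lemma 5.1 shows that $\omega\ne\emptyset$. An eigenfunction vanishing in $\omega$ also satisfies $P\phi=0$ in $\omega\cap\Omega$, so it is zero by Theorem 2.1(d). Thus $\mathcal N=\{0\}$. By (5.3), the adjoint of
$$
f\longmapsto\int_0^Te^{itA}(1_\omega f)\,dt
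$$
is bounded below. This map therefore has a bounded right inverse, and Duhamel's formula solves (1.1).

Part (b) is (5.3) with $v=A^{1/2}u_0$. ∎

**Remark 5.1.** In the unit disc, every strip $\omega=\{x\in\overline\Omega:|x_2|<\varepsilon\}$ satisfies Assumption 2.2 for some $L$. Indeed, the angular momentum $X\wedge\dot X$ is constant along a ray. If its modulus is below $\varepsilon$, every chord meets $\omega$. Otherwise the polar angle turns at rate at least $\varepsilon$. A thin strip contains no boundary set of multiplier type, since such a set covers at least half of the circle.

**Remark 5.2.** For every $s\in(0,1)$, estimate (5.2) applies to a single eigenfunction. Under Assumption 2.2 it gives, for all large $j$,
$$
\|\phi_j\|_{L^2(\omega)}^2+\lambda_j^{-1}\|\gamma\phi_j\|_{L^2(\Sigma)}^2\ge\delta/L.
$$

### 5.2. Sharpness

The restriction on $s$ cannot be removed, as was known in one dimension [3]. For $s=1/2$, the geometric condition and the time are necessary apart from borderline cases, as for the wave equation [2, 8].

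**Theorem 5.2.** *In each of the following cases, the lower bound in (5.3) fails on every closed subspace of finite codimension in $L^2(\Omega)$.*

(a) *$s<1/2$, $\Sigma=\emptyset$ and $\Omega\not\subset\overline\omega$, with $T>0$ arbitrary.*

(b) *$s=1/2$, and some ray with $X(0)\in\Omega$ avoids $\overline\omega\cup\overline\Sigma$ on $[0,T]$ and is determined on $[0,T]$ by $X(0)$ and $\dot X(0)$.*

By Lemma 2.2, the uniqueness required in (b) holds whenever all contacts are transversal.

*Proof.* Given $x_0\in\Omega$, $|\xi_0|=1$ and $\psi\in C_c^\infty$ with $\|\psi\|=1$, set
$$
\psi_h(x)=h^{-n/4}\psi\big((x-x_0)/\sqrt h\big)e^{ix\cdot\xi_0/h}.
$$
For small $h$ it is supported in $\Omega$, and Plancherel's theorem gives $(h^{2s}P-1)\psi_h\to0$. Hence $v_h=\Pi\psi_h/\|\Pi\psi_h\|$ satisfies (3.3), and $v_h-\psi_h\to0$. By interpolation, $\langle hD\rangle^{1/2}(v_h-\psi_h)\to0$ as well. For tangential $g$, Lemma 3.1 now gives
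$$
|(\widehat gu_h(t),u_h(t))-g(x_0,\xi_0)|\le C|t|+o(1).\tag{5.8}
$$
The sequence $v_h$ tends weakly to zero, and the observation map is bounded in both cases. So it suffices to show that the observation of $v_h$ tends to zero.

In case (a), choose $x_0\notin\overline\omega$ and $g=c\ge0$, with $c(x_0)=0$ and $c=1$ on $\omega$. We have $e^{-itA}v_h=u_h(\nu t)$ with $\nu=2sh^{1-2s}\to0$. The claim follows from (5.8).

In case (b), let $(x_0,\xi_0)$ be the initial data of the given ray. Take $g=c(x)\xi_0\cdot\xi$, where $c\in C_c^\infty(\Omega)$, $0\le c\le1$, and $c=1$ exactly at $x_0$. By (5.8), the random ray of Theorem 4.1 satisfies
$$
\mathbb Eg(X(t),\dot X(t))\ge1-C|t|\quad\text{for a.e. }t.
$$
Letting $t\downarrow0$ shows that it almost surely starts from $(x_0,\xi_0)$. It then coincides with the given ray on $[0,T]$. Since $G=A$, formulas (4.2) and (4.3), together with (5.1), show that $\mathcal Ou_h\to0$ in $L^2(0,T)$. ∎

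## 6. Extension to ergodic billiards

Section 3 needs only a $C^{1,1}$ boundary. It therefore yields a fractional version of the quantum ergodicity theorem of [10, 21], in a class of domains that includes the Bunimovich stadium [6]. Let $\mu_L$ be the normalized Liouville measure on $\mathcal S$, and put $h_j=\lambda_j^{-1/(2s)}$.

**Theorem 6.1.** *Let $0<s<1$. Suppose that $\Omega$ is $C^{1,1}$, and that $\partial\Omega$ is $C^2$ outside a closed set of surface measure zero. Suppose that the billiard flow is defined $\mu_L$-almost everywhere and is ergodic. Then, along a set of indices of density one,*
$$
(a(x,h_jD)\phi_j,\phi_j)\to\int a\,d\mu_L\qquad\text{for all }a\in C_c^\infty(\mathbb R^{2n}).
$$

*Proof.* Let $\mathcal M$ be the set of probability measures on $\mathcal S$ that annihilate $\xi\cdot\nabla_xb$ for every product $b$ of tangential symbols. It is convex and weakly compact. By Lemma 3.2 and Theorem 3.1(a), every semiclassical limit of the $\phi_j$ lies in $\mathcal M$. So we can choose $\mu_j\in\mathcal M$ such that
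$$
(a(x,h_jD)\phi_j,\phi_j)-\int a\,d\mu_j\to0\quad\text{for all }a.
$$

We now use the usual averaging argument. If the theorem fails, there are a real $a$, a number $\varepsilon>0$ and a set $J$ of positive upper density such that
$$
\int a\,d\mu_j\ge\int a\,d\mu_L+\varepsilon\qquad(j\in J).
$$
Average $\mu_j$ over $J\cap[1,m]$, along a sequence of $m$ that realizes the upper density. Let $\bar\mu\in\mathcal M$ be a limit of these averages. Then $\bar\mu\ne\mu_L$.

For real $c\in C_c^\infty(\mathbb R^n)$ and $\psi\in C^\infty(\mathbb S^{n-1})$,
$$
\int c^2\psi^2d\mu_j=\|\chi(h_jD)\psi(D/|D|)(c\phi_j)\|^2+o(1).
$$
Since $\mathcal E(u,u)\le\|\nabla u\|^{2s}\|u\|^{2-2s}$, the min-max principle gives $h_m^{-n}\le Cm$. The sum over $j\le m$ of the squared norms above is therefore at most
$$
\big\|1_{\{|D|\le2/h_m\}}\psi(D/|D|)\,c\big\|_{\rm HS}^2\le Cm\iint c^2\psi^2\,dx\,dS(\xi).
$$
Hence $\bar\mu=F\mu_L$ with $F$ bounded.

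Symbols $b$ supported in $\Omega$ show that $\xi\cdot\nabla_xF=0$. So $F$ is constant on almost every chord and has boundary values. Integration along chords gives
$$
\int_{\partial\Omega}\int_{\mathbb S^{n-1}}F\,b\,N\cdot\xi\,dS(\xi)\,dS(x)=0
$$
for all products $b$ of tangential symbols. Near a $C^2$ boundary point we may take $b=c(x)(\xi')^\beta$. Polynomials in $\xi'$ are dense in the continuous functions on a closed hemisphere. Thus, almost everywhere on the boundary, $F$ takes the same value at a direction and at its reflection.

So $F$ is invariant under the billiard flow. Ergodicity gives $F=1$, contradicting $\bar\mu\ne\mu_L$. ∎

## 7. Conclusion

We have proved that the geometric control condition is sufficient for exact interior controllability of the fractional Schrödinger equation in bounded $C^2$ domains. The result covers the whole range $1/2\le s<1$ in which localized control is possible. The proof isolates the contribution of the singularity $d^s$, reconstructs it from interior quantities, and eliminates it. The propagation theorem and quantum ergodicity hold for all $s\in(0,1)$.

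Three questions are left open.

- For pure boundary observation we have shown that $\mathcal N$ is finite dimensional, but not that it is trivial. This would require unique continuation for eigenfunctions from the condition $\gamma\phi=0$ on $\Sigma$.
- Our control theorem requires a $C^2$ boundary, whereas the multiplier result of [3] allows $C^{1,1}$.
- For $s>1/2$ we do not claim that the geometric control condition is necessary.
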